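# Cuspidal fibrations and the geography of surfaces in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field of any characteristic $p>0$, we describe the set of invariants $(\chi(\mathcal O_S),K_S^2)$ of minimal surfaces of general type. Up to finitely many pairs, it consists of the lattice points of an explicit cone, with finitely many lines parallel to the upper edge removed. For $p=5$ we find these lines: with finitely many exceptions, a pair occurs if and only if $K^2\ge 2\chi-6$ and $32\chi-K^2$ lies in the semigroup generated by $11$, $12$ and $18$.

## 1. Introduction

Let $S$ be a minimal smooth projective surface of general type over an algebraically closed field $\mathbf k$. Because of Noether's formula
$$12\chi(\mathcal O_S)=K_S^2+c_2(S),\tag{1}$$
its Chern numbers carry the same information as the pair $(\chi(\mathcal O_S),K_S^2)$. The geography problem asks for the set $\mathcal G\subset\mathbb Z^2$ of all such pairs. Over $\mathbb C$, the inequalities of Noether and Miyaoka–Yau give $2\chi-6\le K^2\le 9\chi$. Persson [Pe] and Chen [Ch] filled large parts of this region, but the exact shape of $\mathcal G$ along the upper edge is not known.

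From now on $\mathbf k$ has characteristic $p>0$; the problem in this setting is [Gu, Question 1.1]. Noether's inequality still holds [L1], while the Miyaoka–Yau inequality does not. The ratios $c_1^2/c_2$ are dense in $[2,\infty)$ by [CU], and Raynaud's surfaces [Ra] have $c_2<0$. Shepherd-Barron [SB] showed that a surface with $c_2<0$ is fibred by singular rational curves. Building on this and on [Gu], Gu, Sun and Zhou [GSZ] proved $K^2\le32\chi$, with examples of equality for $p=2,5$. These results bound $\mathcal G$. Our aim is to describe $\mathcal G$ itself.

For $p\ge5$ put $A=(p^2-4p-1)/4$. Define a primitive vector $R\in\mathbb Z^2$ and a linear form $\delta$ vanishing on it, the *defect*, as follows.

| | $R$ | $\delta(\chi,K^2)$ |
|---|---|---|
| $p=2$ | $(1,32)$ | $32\chi-K^2$ |
| $p=3$ | $(1,22)$ | $22\chi-K^2$ |
| $p\ge5$ | $(A,\,3p^2-8p-3)$ | $(3p^2-8p-3)\chi-AK^2$ |

**Theorem 1.1.** *In every characteristic $p>0$ there is a subset $\Gamma\subset\mathbb N$ with finite complement, containing $0$ but not $1$, such that $\mathcal G$ differs from*
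$$\{(\chi,K^2)\in\mathbb Z^2:\ K^2\ge2\chi-6,\ \ \delta(\chi,K^2)\in\Gamma\}$$
*by a finite set.*

So the geography has infinitely many gaps, and almost all of them are accounted for by finitely many lines. For $p\ge5$ we place $\Gamma$ between two explicit numerical semigroups (Corollary 4.2). They coincide in characteristic five.

**Theorem 1.2.** *If $p=5$, then $\delta=32\chi-K^2$ and $\Gamma=11\mathbb N+12\mathbb N+18\mathbb N$. Thus exactly $31$ lines are missing, the lowest being $K^2=32\chi-61$. They contain no point of $\mathcal G$ with $\chi\ge5$.*

The upper edge is governed by the following fibrations. Call a relatively minimal fibration $f:S\to C$ *extremal* if its geometric generic fibre is a rational curve and

- has arithmetic genus $(p-1)/2$, when $p\ge5$;
- has arithmetic genus $2$, when $p=3$;
- has arithmetic genus $2$ and a single singular point, when $p=2$.

The genus of $C$ is arbitrary. We define $\Gamma$ to be the set of defects of extremal fibrations. The reason that whole lines appear in Theorem 1.1 is the next result.

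**Theorem 1.3.** *If $S$ has an extremal fibration, then $(\chi(\mathcal O_S),K_S^2)+jR\in\mathcal G$ for all sufficiently large integers $j$.*

We prove it by a base change that keeps one copy of each reducible fibre and is wildly ramified on all the other sheets.

For $p\ge5$, the vector $R$ has the slope of Raynaud's surfaces. The inequality $\delta\ge0$ is then [Gu, Conjecture 1.4], which was treated for $p=5$ in [Gu] and for hyperelliptic Albanese fibrations in [GSZ]. We need it in general, together with the exact contribution of each fibre, and prove it on the way. We do not list the finitely many exceptional pairs, and for $p\ne5$ we do not identify all the missing lines.

Several tools are borrowed. Quotients by foliations go back to Rudakov and Shafarevich [RS]. The hyperelliptic fibrations $y^2=x^p+\phi$ were studied in [Ra] and [Gu], and their fibres for $p=5$ were classified in [IT]. Our treatment of genus two follows Horikawa [Ho] and Xiao [Xi], and §4.1 adapts Persson's method.

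The plan is the following. In §2 we compute the invariants of extremal fibrations and show that every surface near the upper edge has one. In §3 we prove Theorem 1.3 (=Theorem 3.2) and deduce Theorem 1.1 from two existence statements. In §4 we construct the required examples and prove Theorem 1.2.

**Conventions**

- A fibration $f:S\to C$ is a morphism from a smooth projective surface onto a smooth curve with $f_*\mathcal O_S=\mathcal O_C$. Its geometric generic fibre is integral and unibranch.
- We write $g$ for the arithmetic genus of the fibres, $b=g(C)$, and $\delta(S)=\delta(\chi(\mathcal O_S),K_S^2)$.
- For $v\in C$, the number of components of $f^{-1}(v)$ is $e_v+1$, and $e=\sum_v e_v$.
- $\{x\}$ is the fractional part of $x$, and $0\in\mathbb N$.

## 2. Numerical invariants of extremal fibrations

### 2.1. Fibrations by rational curves

**Lemma 2.1.** *Let $f:S\to C$ be a fibration.*

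1. *If the geometric generic fibre is rational, then $c_2(S)=-4(b-1)+e$.*
2. *If $f$ is relatively minimal and $g,b\ge2$, then $S$ is minimal of general type.*

*Proof.* (1) By Tsen's theorem, after a purely inseparable base change $B\to C$ the surface $S$ is dominated by a smooth surface birationally ruled over $B$. The rational étale cohomology of $S$ is a direct summand of that of this surface. Hence $b_1(S)=2b$, and $H^2(S)$ is spanned by fibre components and one horizontal curve. Zariski's lemma gives $b_2(S)=2+e$.

(2) All curves of geometric genus at most one are vertical, and $K_S$ is nef on vertical curves. So $S$ is minimal and not ruled. Since $K_S$ has positive degree on the fibres of $f$, it is not numerically trivial, and $S$ has no fibration of arithmetic genus one. ∎

For a foliation $\mathcal F$ on a normal surface $Y$, let $K_{\mathcal F}$ be the divisor of poles minus zeros of a rational generator. If $\mathcal F$ is $p$-closed and $\pi:Y\to Y/\mathcal F$ is the quotient, then by [RS]
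$$\pi^*K_{Y/\mathcal F}=K_Y+(p-1)K_{\mathcal F}.\tag{2}$$

Given $f:S\to C$, let $B\to C$ be the purely inseparable cover of degree $p$, and let $\rho:Y\to B$ be the normalization of $S\times_CB$. Then $S=Y/\mathcal F$, where $\mathcal F$ is generated by the derivation $D$ over $\mathbf k(S)$ with $Dt=1$ for a local parameter $t$ on $B$. Such a $D$ has no divisorial zeros where $t$ is a coordinate, so
$$K_{\mathcal F}-\rho^*K_B\ \text{ is effective.}\tag{3}$$

### 2.2. The case $p\ge5$

In this subsection $g=(p-1)/2$. Then $A=g^2-g-1$ and $\delta=4p\chi+Ac_2$.

An *Abel equation* on a curve $B$ of genus $b$ is an equation
$$du=\omega_3u^3+\omega_1u+\omega_0,\tag{4}$$
where the $\omega_i$ are rational $1$-forms on $B$ and $\omega_3\ne0$. It lifts derivations of $\mathbf k(B)$ to $\mathbf k(B)(u)$, and so defines a foliation $\mathcal F$ on $B\times\mathbb P^1$. We call it *integrable* if $\mathcal F$ is $p$-closed. The quotient is then fibred over $C=B^{(p)}$, and we take its relatively minimal model.

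**Lemma 2.2.** *The fibrations obtained from integrable Abel equations are exactly the extremal ones.*

*Proof.* On the generic fibre, the foliation of (4) has a simple pole at $u=\infty$ and no other. So (2) shows that the quotient has genus $(p-1)/2$. It is geometrically rational by construction.

Conversely, let $f$ be extremal and let $Y$ be as in (3). On generic fibres, (2) reads
$$p-1=2g(Y_\eta)+(p-1)\deg K_{\mathcal F}.$$
If $\deg K_{\mathcal F}=0$, the generic fibre of $f$ stays regular over $\mathbf k(C)^{1/p}$ and is therefore smooth, which is false. Thus $g(Y_\eta)=0$, and the polar divisor of $D$ is a rational point. Choose a coordinate $u$ on $Y_\eta\cong\mathbb P^1$ with its pole there. Then $Du$ is a cubic polynomial in $u$, and a translation removes the quadratic term. ∎

Fix an integrable equation and a point $v\in B$ with parameter $t$. Put $n=n_v=\operatorname{ord}_v\omega_3+1$ and $w=t^{n/2}u$. The lift of $t\partial_t$ is
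$$D=t\partial_t+(\lambda w^3+\mu w+\nu)\partial_w,\tag{5}$$
where $\lambda$ is a unit, $\mu=n/2+\langle\omega_1,t\partial_t\rangle$ and $\nu=t^{n/2}\langle\omega_0,t\partial_t\rangle$.

**Lemma 2.3.** *The coefficients $\mu,\nu$ are integral. The reduction $Q(w)$ of the cubic in (5) has three simple roots $r_i$, and $Q'(r_i)\in\mathbb F_p^*$.*

*Proof.* Since $D$ is $p$-closed and $Dt=t$, we have $D^p=D$. Suppose that $\gamma=\max(-\frac12\operatorname{ord}\mu,-\frac13\operatorname{ord}\nu)$ is positive. Over a tame extension put $w=t^{-\gamma}w_1$. The leading part of $D$ becomes $t^{-2\gamma}Q_1(w_1)\partial_{w_1}$, where $Q_1$ is a cubic over $\mathbf k$ without quadratic term and is not a monomial. Comparing leading parts in $D^p=D$ gives $(Q_1\partial_{w_1})^p=0$. But $Q_1$ has a simple root $r$, and the linear part of $(Q_1\partial_{w_1})^p$ at $r$ is $Q_1'(r)^p\neq0$. This is a contradiction.

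So $\mu,\nu$ are integral and $(Q\partial_w)^p=Q\partial_w$. At a multiple root the left side would vanish to higher order than the right. At a simple root we get $Q'(r_i)^p=Q'(r_i)$. ∎

A *type* is a tuple $\tau=(N;a_1,a_2,a_3)$ with $0<a_i<N$ and $N\mid a_1+a_2+a_3$, such that either

- $N=p$ (*first kind*), or
- $N=2p$, $a_3=p$ and $a_1$ is prime to $2p$ (*second kind*).

If $n$ is even, we attach to $v$ the type $\tau_v$ of the first kind with $a_i\equiv1/Q'(r_i)\pmod p$. If $n$ is odd, then $\nu$ has half-integral order or is zero, so $Q=\bar\lambda w^3+\bar\mu w$. In that case $\tau_v$ is the type of the second kind with $a_1\equiv1/(2\bar\mu)\pmod p$. Almost all points have the *trivial* type $(2p;1,p-1,p)$.

The *star* of $\tau$ is the following normal crossing fibre of smooth rational curves. It has a central curve of multiplicity $m_0=N$, with three chains attached. The multiplicities along the $i$-th chain are $m_1=a_i,m_2,\dots$, where $m_{j+1}$ is the least nonnegative residue of $-m_{j-1}$ modulo $m_j$; the chain stops before $0$. Let $e(\tau)+1$ be the number of components left after contracting $(-1)$-curves as long as possible.

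Let $J(\tau)$ be the set of $j$ prime to $N$ with $0<j<N/2$ and $\sum_i\{a_ij/N\}=2$. Put
$$\chi(\tau)=\sum_{j\in J(\tau)}\Big(1-\frac{2j}N\Big)+\begin{cases}g/2p,&N=p,\\0,&N=2p,\end{cases}\qquad \delta(\tau)=4p\chi(\tau)+Ae(\tau).$$
These numbers are nonnegative. They vanish for the trivial type, whose star is the embedded resolution of an irreducible fibre with a cusp $y^2=x^p$.

**Theorem 2.4.** *For the extremal fibration of an integrable Abel equation,*
$$\chi(\mathcal O_S)=\frac Ap(b-1)+\sum_v\chi(\tau_v),\qquad c_2(S)=-4(b-1)+\sum_ve(\tau_v).$$
*Hence $\delta(S)=\sum_v\delta(\tau_v)\ge0$. The number of points of the first kind is even.*

*Proof.* The last assertion follows from $\sum(n_v-1)=2b-2$.

Let $Z\subset B$ be a finite set containing the zeros of $\omega_3$ and the poles of all $\omega_i$. We construct a normal surface $Y\to B$ with function field $\mathbf k(B)(u)$. Outside $Z$ it is the $\mathbb P^1$-bundle with coordinate $u$. At $v\in Z$ with $n_v$ even it is the $\mathbb P^1$-bundle with coordinate $w$. At $v\in Z$ with $n_v$ odd it is the quotient of the $\mathbb P^1$-bundle with coordinate $w$ over $\mathcal O_v[\sqrt t]$ by $(\sqrt t,w)\mapsto(-\sqrt t,-w)$. Let $X=Y/\mathcal F$.

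*The singularities of $X$.* Outside $Z$ the foliation is nonsingular, so $X$ is smooth there, with irreducible fibres. Over $v\in Z$, on the $\mathbb P^1$-bundle with coordinate $w$, its singular points are $w=r_i$. There $D^p=D$ defines an action of $\mu_p$. This action can be formally linearized with $t$, or $\sqrt t$, as one coordinate.

If $n_v$ is even, the weights are $(1,Q'(r_i))$, so $X$ has three cyclic quotient singularities $\frac1p(a_i,1)$. If $n_v$ is odd, there are again three singular points:

- At $w=0$ the weights are $(\frac12,\bar\mu)$. Together with the involution this gives $\frac1{2p}(a_1,1)$.
- The other two roots are exchanged by the involution and have weights $(\frac12,-2\bar\mu)$. They give one point $\frac1p(a_2/2,1)$.
- At $w=\infty$ the quotient by $\mathcal F$ is smooth, and the involution gives a point $\frac12(1,1)$.

The fibre $t^p=0$ of $X$ has multiplicity $N$. So the fibre of the minimal resolution $\widetilde X$ is the star of $\tau_v$. Lemma 2.1 now gives the formula for $c_2(S)$.

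*The canonical class of $X$.* Let $F$ be a fibre of $Y$, and let $\Sigma_0,\Sigma_\infty$ be the disjoint curves $u=0$ and $u=\infty$. Put
$$m=\sum_{v\in Z}n_v=2b-2+|Z|,$$
and let $r$ be the number of $v\in Z$ with $n_v$ odd. The divisor of $u$ gives $\Sigma_0\equiv\Sigma_\infty+\frac m2F$. Thus $\Xi=\Sigma_\infty+\frac m4F$ satisfies $\Xi^2=0$ and $\Xi\cdot F=1$. The divisor of $\omega_3\wedge du/u$ gives
$$K_Y\equiv-2\Xi+(2b-2+r/2)F.$$
Near $v\in Z$, the lift of the vector field dual to $\omega_3$ is $\lambda^{-1}t^{-n_v}D$. Hence $K_{\mathcal F}\equiv\Sigma_\infty+mF=\Xi+\frac{3m}4F$. By (2),
$$K_X^2=\frac{2(p-3)}p\Big(2b-2+\frac r2+\frac{3(p-1)}4m\Big).\tag{6}$$

*Noether's formula on $\widetilde X$.* Let $\mathrm s(a,N)=\sum_{j\bmod N}((j/N))((aj/N))$ be the Dedekind sum, which depends only on $a/N$. Resolving a point $\frac1n(a,1)$ changes $K^2$ plus the number of fibre components by $2-2/n-12\,\mathrm s(a,n)$; see [HZ]. Combine this with (6) and Lemma 2.1. The coefficient of $b-1$ in $12\chi(\mathcal O_S)$ is $12A/p$. Since
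$$\frac{3(p-3)(p-1)}{2p}+6-\frac6p=\frac{(p-3)(3p-1)}{2p}+5-\frac3p=\frac{3(p^2-1)}{2p},$$
a point of either kind contributes $g(g+1)/2p-\sum_i\mathrm s(a_i,N)$ to $\chi(\mathcal O_S)$.

In $\sum_i\mathrm s(a_i,N)$, the terms with $j$ not prime to $N$ vanish. For the other $j<N/2$, the sum $\sum_i((a_ij/N))$ equals $\frac12$ if $j\in J(\tau)$ and $-\frac12$ otherwise. The sum of $\frac12-j/N$ over all these $j$ is $g^2/2p$ for $N=p$ and $g(g+1)/2p$ for $N=2p$. So the contribution is $\chi(\tau_v)$. ∎

### 2.3. Fibrations of genus two

Let $p$ be arbitrary and let $f$ be relatively minimal of genus two. Its generic fibre is a double cover of $\mathbb P^1$. Extend this line to a $\mathbb P^1$-bundle $P\to C$. The normalization $X$ of $P$ in $\mathbf k(S)$ is a *Weierstrass model*. Locally over $C$ it has an equation $y^2+hy=\Phi$, with binary forms $h,\Phi$ of degrees $3,6$.

Put $M^{-1}=\mathcal O_X/\mathcal O_P$. Let $V$ be the direct image of $\omega_{P/C}\otimes M$ on $C$, and let $d=\deg V$. Then $P=\mathbb P(V)$, $M=\mathcal O(3)\otimes(\det V)^{-1}$, and
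$$\chi(\mathcal O_X)=b-1+d,\qquad K_X^2=8(b-1)+2d.$$
Define the Horikawa number $H$ by
$$K_S^2=2\chi(\mathcal O_S)+6(b-1)+H.\tag{7}$$
It is the change in $K^2-2\chi$ when $X$ is resolved and then contracted to $S$, so it is a sum of local terms $H_v$. The bundle $P$ can be changed at one point at a time. Hence $H_v$, like $e_v$, depends only on the generic fibre over the completion at $v$. It vanishes if some model has only rational double points over $v$.

If the geometric generic fibre is rational, then (1), (7) and Lemma 2.1 give
$$10\chi(\mathcal O_S)=2(b-1)+H+e,\qquad 32\chi(\mathcal O_S)-K_S^2=2H+3e.\tag{8}$$

Suppose now that the local equations are $y^2=\Phi$. For $p=2$ this means that the cover is inseparable. The *multiplicity* $m$ of a point is the order of $\Phi$ there, maximized under addition of squares if $p=2$. The cover is singular over the point exactly when $m\ge2$.

Blow up such a point, with exceptional curve $E$, and normalize. Put $l=\lfloor m/2\rfloor$. Then $M$ becomes $M-lE$, and $\chi$ and $K^2$ drop by $l(l-1)/2$ and $2(l-1)^2$. On the cover this step is the normalized blow-up of the singular point. By Lipman's theorem [Lp] the process therefore ends with a smooth surface $\widetilde S$, the canonical resolution.

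Assume that all points of $P$ have $m\le3$. The charts of the blow-up show the following, in every characteristic.

- A double point is followed by points with $m\le2$.
- A triple point is followed by points with $m\le4$. The value $4$ requires the cubic form to be a cube, so that the new equation is $y^2=t(x^3+t\,\Phi_1)$ with $E=\{t=0\}$.
- In that case the quartic form is $t(x^3+\cdots)$, so the next points have $m\le3$. After the fourfold point is blown up, $E^2=-2$ and the equation along $E$ is $y^2=t\cdot\text{unit}$. The reduced preimage of $E$ is thus a $(-1)$-curve.

If $c$ is the number of fourfold points, we obtain
$$\chi(\mathcal O_S)=b-1+d-c,\qquad H=\#\{\text{contractions in }\widetilde S\to S\}\ge c.\tag{9}$$

**Lemma 2.5.** *Suppose that a model $y^2=\Phi$ has over $v$ an integral fibre with two cusps, near which $\Phi=u_ix_i^3+u_i't^{6k_i+1}$ with units $u_i,u_i'$ and $k_i\ge0$. Then $H_v=e_v=k_1+k_2$, and this is also the number of fourfold points over $v$.*

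*Proof.* Blowing up a triple point and then a fourfold point lowers $k_i$ by one. Repeat this, and contract the resulting $(-1)$-curves. If $k_1+k_2>0$, what remains is a chain of $k_1+k_2+1$ curves of multiplicity one, with cuspidal ends and $(-2)$-curves in between. This fibre is minimal. ∎

**Proposition 2.6.** *Let $p\le3$, and suppose that the geometric generic fibre is rational.*

1. *If $p=3$, there are integers $c,d\ge0$ with $H\ge c$, $e\ge c$ and $4\delta(S)=3(H-c)+7(e-c)+10d$.*
2. *If $p=2$ and $f$ is not extremal, then $3K_S^2\le80\chi(\mathcal O_S)$.*

*Proof.* Write $\Phi=\sum\Phi_ix^i$. Let $p=3$. The sextic is squarefree over $\mathbf k(C)$, so its geometric roots have multiplicity $1$ or $3$. Rationality forces
$$\Phi=a(x^3-\phi_1)(x^3-\phi_2),\tag{10}$$
where $\phi_1\ne\phi_2$ lie in a separable extension of degree at most two and are not cubes there.

Let $p=2$, with $f$ not extremal. There are then two singular points, and $h$ vanishes doubly at each because they are unibranch. So $h=0$. The singular points are the zeros of $\Phi_1+\Phi_3x^2+\Phi_5x^4$, whence $\Phi_3\ne0$.

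In both cases $\Phi_3^2-4\Phi_0\Phi_6$ is a nonzero section of $(\det V)^2$. So $d\ge0$ for every model.

If a point of $P$ has $l\ge2$, the elementary transformation at that point produces a point with $l'=3-l\le1$. This lowers $\chi(\mathcal O_X)$, hence $d$. A model with minimal $d$ therefore satisfies (9), and so $H\ge b-1-\chi(\mathcal O_S)$. By (7),
$$K_S^2\ge\chi(\mathcal O_S)+7(b-1).$$
Together with $K_S^2\le12\chi(\mathcal O_S)+4(b-1)$ this proves (2).

For $p=3$ we choose $P$ more carefully. Let $\widehat S\to S$ be the blow-up of the $r$ isolated fixed points of the hyperelliptic involution, and let $\widehat P$ be the smooth quotient. Minimize $d$ among the bundles $P$ dominated by $\widehat P$. Every point with $m\ge2$ is blown up in $\widehat P$, so the preceding argument applies, and $\widehat S$ dominates $\widetilde S$. The involution has no isolated fixed points on $\widetilde S$, so $\widetilde S$ also dominates $\widehat S$. Thus $\widetilde S=\widehat S$.

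The $r$ exceptional curves map to vertical $(-2)$-curves in the branch locus, on which $M$ has degree $-1$. None of these is the strict transform of a fibre of $P$, since on such a curve the degree would be $3-l_1-l_2$ with $l_1\le1$ and $l_2\le2$. So they all come from triple points. The resolution therefore has at least $r+c$ steps, and $e\ge c$.

Finally (8) and (9) give $\delta(S)=H+2e-2(b-1)$ and $8(b-1)=H+e+10(c-d)$. The formula in (1) follows. ∎

### 2.4. Surfaces of large slope

We use the following known results.

**Theorem 2.7.**

1. *([SB], [Ta]; see [GSZ, §3].) A minimal surface of general type with $c_2<0$ has a fibration, its Albanese fibration, with $g,b\ge2$ and rational geometric generic fibre. Moreover $p-1$ divides $2g$.*
2. *([GSZ, Theorem 1.5].) A minimal surface of general type has $\chi>0$. If $K^2>18\chi$, its Albanese fibration has genus two.*
3. *([GSZ, Theorem 1.1].) A relatively minimal fibration of genus two satisfies $K_{S/C}^2\ge2\deg f_*\omega_{S/C}$. In particular $H\ge0$.*

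**Proposition 2.8.** *There is $\varepsilon>0$ such that every minimal surface of general type without an extremal fibration has $\delta(S)\ge\varepsilon\chi(\mathcal O_S)$. Moreover $\Gamma\subset\mathbb N$ and $1\notin\Gamma$.*

*Proof.* The slope of $R$ exceeds $12$, so for the first assertion we may assume $c_2<0$. For $p\le3$ it then follows from Theorem 2.7(2) and Proposition 2.6(2).

Let $p\ge5$. The Albanese fibration has $g\ge p-1$. Take $\pi:Y\to S$ as in (3), and put $L=\pi^*K_S$ and $h=2g-2$. We claim that $L\cdot K_Y\ge-L^2/h$. This can be checked on a resolution of $Y$, and it is clear if that surface is not ruled. Otherwise it is a blow-up of a $\mathbb P^1$-bundle over $B$, and we can write
$$L\equiv h\Xi+xF-\sum m_iE_i,\qquad K\equiv-2\Xi+(2b-2)F+\sum E_i.$$
Here $\Xi^2=0$, $\Xi\cdot F=1$, and the $E_i$ are total transforms. Since $L$ is nef, $0\le m_i\le h$. So
$$L\cdot K+L^2/h=h(2b-2)+\sum m_i(1-m_i/h)\ge0,$$
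as claimed.

Intersecting (2) with $L$ and using (3), we get $pK_S^2(1+1/h)\ge(p-1)h(2b-2)$. As $h\ge2p-4$, this gives
$$K_S^2\ge\frac{4(p-2)^2}p(b-1),\qquad\text{hence}\qquad \frac{12\chi(\mathcal O_S)}{K_S^2}\ge1-\frac p{(p-2)^2}.$$
On the line $\delta=0$ the same ratio is $1-4p/(3p^2-8p-3)$. This is strictly smaller, because $p^2-8p+19>0$. The first assertion follows.

The assertions on $\Gamma$ follow from (8) and $H\ge0$ for $p=2$, and from Proposition 2.6(1) for $p=3$. For $p\ge5$, Theorem 2.4 gives $\Gamma\subset\mathbb N$. If $p\ge7$ then $1\notin\Gamma$, because $4p\chi(\tau)$ is an even integer and $A\ge5$. For $p=5$ see the table in §4.3. ∎

## 3. Wild base change and the geography theorem

Put $\ell=10$ if $p=2$, and $\ell=2p$ otherwise.

**Lemma 3.1.** *Let $C$ be a curve of genus $b$, and let $q$ be a multiple of $p$ whose prime factors divide $\ell$. Fix $r\ge1$, distinct points $v_1,\dots,v_{r+q}$ with local parameters, and a number $\sigma_0>0$. Fix integers $d_1,\dots,d_r$ with $d_i+1$ prime to $q$, and put $d_i=0$ for $i>r$. Let $b'$ be sufficiently large, with*
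$$2b'-2\equiv(q+1)(2b-2)+\sum d_i\pmod\ell.$$
*Then there are $r'\in[r,r+q]$ and a separable cover $C'\to C$ of degree $q+1$ and genus $b'$, étale outside $v_1,\dots,v_{r'}$, with exactly two points over each of these. One point is unramified. At the other, the given parameter is*
$$t=s^q(1+\eta),\qquad\operatorname{ord}_s\eta=\sigma_i\ge\sigma_0,\tag{11}$$
*for a parameter $s$, and the different exponent is $q-1+\sigma_i\equiv d_i\pmod\ell$.*

*Proof.* Choose $r'\equiv1-b'\pmod{q+1}$ in the given range, and put
$$\Sigma=2b'-2-(q+1)(2b-2)-r'(q-1).$$
This number is divisible by $q+1$ and congruent to $\sum_{i\le r'}(d_i+1-q)$ modulo $\ell$. For large $b'$ we can write $\Sigma=\sum_{i\le r'}\sigma_i$ with $\sigma_i\ge\sigma_0$ and $\sigma_i\equiv d_i+1-q\pmod\ell$. Each $\sigma_i$ is prime to $q$.

Since $\operatorname{Pic}^0(C)$ is divisible and $\Sigma$ is large, there are an effective divisor $E$ avoiding the $v_i$ and a function $\epsilon$ with $\operatorname{div}\epsilon=\sum\sigma_iv_i-(q+1)E$. Define $C'$ by
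$$x^q(x-1)=\epsilon.$$
The derivative of the left side is $x^q$, and the poles of $\epsilon$ have orders divisible by $q+1$. So the cover is étale away from the zeros of $\epsilon$. Over $v_i$ there is an unramified point with $x=1$ and a point of ramification index $q$ with $\operatorname{ord}x=\sigma_i$.

If the equation were reducible, it would have a root in $\mathbf k(C)$ taking the value $1$ at every zero of $\epsilon$. This root would have no zeros and so would be constant, which is impossible.

At the ramified point write $\epsilon=t_0^{\sigma_i}$ and extract a $\sigma_i$-th root of $x$. This gives (11) for $t_0$. If $t=\varphi(t_0)$ is another parameter, then $\varphi(s^q)$ is the $q$-th power of a parameter, and $\varphi(t_0)/\varphi(s^q)-1$ again has order $\sigma_i$. So (11) holds for $t$. By Hurwitz's formula the genus is $b'$. ∎

**Theorem 3.2.** *Let $f:S\to C$ be extremal. For all large $j$ there is an extremal fibration $S'\to C'$ with $g(C')=b+j\ell/2$ and invariants $(\chi(\mathcal O_S),K_S^2)+jR$. The surface $S'$ is minimal of general type.*

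*Proof.* We apply Lemma 3.1 with $\ell\mid q$, all $d_i=0$ and $b'=b+j\ell/2$, and take the relatively minimal model of the base change. It is extremal because the cover is separable, and of general type by Lemma 2.1.

Among $v_1,\dots,v_r$ we include every point at which one of the local invariants used below is nonzero. Each such point has exactly one unramified preimage. So it suffices to examine a ramified point. There $\sigma=\sigma_i\equiv1\pmod\ell$, and $dt/t$ is a unit times $s^\sigma ds/s$.

**Case $p\ge5$.** Take $q=2p$ and apply the lemma to the curve $B$ carrying the Abel equation. At a ramified point the new exponent is $n'=qn+\sigma\equiv1\pmod{2p}$. By Lemma 2.3, $\omega_1$ has at most a simple pole, so its pull-back is regular. Hence the new $\bar\mu$ is $n'/2=1/2$, and the type is trivial. By Theorem 2.4, $(\chi,c_2)$ increases by $j(A,-4p)$. Thus $(\chi,K^2)$ increases by $jR$.

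**Case $p=3$.** Take $q=12$ and use equation (10). The expression
$$\theta=\frac{d\phi_1\,d\phi_2}{(\phi_1-\phi_2)^2}$$
is a nonzero rational quadratic differential on $C$. The local invariants we use are $H_v$, $e_v$ and $\operatorname{ord}_v\theta$.

Locally $\phi_i\in\mathbf k((\sqrt t))$, and the nonzero elements of this field have $s$-order divisible by $6$. Computing $d\phi_i$ shows that
$$\phi_i=c_i^3+\text{unit}\cdot s^{n_i},$$
where $n_i-\sigma\in6\mathbb Z$ is independent of $\sigma$. Let $n_0=\operatorname{ord}_s(\phi_1-\phi_2)\in6\mathbb Z$. For large $\sigma$ this is also the order of $(c_1-c_2)^3$. Substitute $c_1+(c_2-c_1)x$ for $x$ and rescale $y$. The equation becomes
$$y^2=\text{unit}\cdot(x^3-u_1s^{n_1-n_0})\big((x-1)^3-u_2s^{n_2-n_0}\big),$$
with units $u_i$.

Write $n_i-n_0=6k_i+1$. By Lemma 2.5 this point contributes $k_1+k_2$ to both $H$ and $e$, while $\theta$ has order $6(k_1+k_2)$ there. The degree of $\theta$ grows by $4(b'-b)=12j$. So $H$ and $e$ both grow by $2j$. By (7) and (8), the invariants increase by $j(1,22)$.

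**Case $p=2$.** Let $G=y^2+hy+\Phi$ be an equation of the generic fibre. Its unique singular point is purely inseparable over $\mathbf k(C)$, is unibranch, and lowers the genus by two. Move it to the origin and complete squares. Over $\mathbf k(C)^{1/q_0}$, for some power $q_0$ of $2$, the equation becomes
$$G_0=y^2+\alpha x^3y+\beta x^5+\gamma x^6,\qquad\beta\ne0.$$
Take $q=10q_0$. At $v_i$, let $G_1$ be the transform of $t\,\partial G/\partial t$ under the same change of coordinates. Since $S$ is smooth, $G_1(0,0)\ne0$.

Regard $G_0$, $G_1$ and the change of coordinates as defined over $\mathbf k((s^{10}))$, through $t^{1/q_0}\mapsto s^{10}$. By (11) and Taylor's formula, the base change has the equation
$$G_0+\eta G_1+O(s^{2\sigma-\kappa})=0,$$
with $\kappa$ independent of $\sigma$. For large $\sigma$ its constant term has order $10k+1$, where $10k-\sigma$ is independent of $\sigma$. Write $\operatorname{ord}_s\beta=10k_0$. Replace $(x,y)$ by $(s^{2k-2k_0}x,s^{5k}y)$ and divide by $s^{10k}$. The orders of all coefficients except those of $y^2$, $x^5$ and $1$ tend to infinity with $\sigma$. We obtain
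$$y^2\equiv\text{unit}\cdot x^5+\text{unit}\cdot s\pmod{s^2}.$$
This model is smooth and has an integral fibre. So $H$ and $e$ are unchanged, and by (8) the invariants increase by $j(1,32)$. ∎

The next two propositions are proved in §4.

**Proposition 3.3.** *In every characteristic, $\mathcal G$ contains all pairs with $2\chi-6\le K^2\le4\chi-79$.*

**Proposition 3.4.** *We have $0\in\Gamma$. Moreover, there is a vector $T\in\mathbb N^2$ of slope less than $4$ with the following property. For each residue class modulo $\delta(T)$ there is $z\in\mathbb Z^2$, with $\delta(z)$ in that class, such that every point of $z+\mathbb NR+\mathbb NT$ is realized by a minimal surface of general type with an extremal fibration.*

*Proof of Theorem 1.1.* The form $\delta$ identifies $\mathbb Z^2/(\mathbb ZR+\mathbb ZT)$ with $\mathbb Z/\delta(T)$. By Proposition 3.4, extremal fibrations on surfaces of general type therefore realize all lattice points in some translate of the cone spanned by $R$ and $T$. In particular $\Gamma$ has finite complement in $\mathbb N$.

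This translate is given by inequalities
$$\delta\ge\delta_0,\qquad K^2\ge\lambda\chi+\kappa,$$
where $\lambda<4$ is the slope of $T$. Together with Proposition 3.3, it covers all but finitely many pairs with $K^2\ge2\chi-6$ and $\delta\ge\delta_0$.

Only finitely many elements of $\Gamma$ are smaller than $\delta_0$. The lattice points with a given defect form a coset of $\mathbb ZR$. So for each of these elements, Theorem 3.2 realizes all but finitely many pairs with that defect and $K^2\ge2\chi-6$.

Conversely, let $S$ be minimal of general type. Noether's inequality [L1] gives $K_S^2\ge2p_g-4\ge2\chi(\mathcal O_S)-6$. If $\delta(S)\notin\Gamma$, then $S$ has no extremal fibration, and Proposition 2.8 gives
$$0<\varepsilon\chi(\mathcal O_S)\le\delta(S)<\delta_0.$$
This leaves finitely many pairs. ∎

## 4. Examples

### 4.1. Surfaces near the Noether line

*Proof of Proposition 3.3.* Write $K^2-2\chi=6(b-1)+c$ with $b\ge0$ and $0\le c\le5$, and put $d=\chi-(b-1)+c$. The hypothesis gives $d\ge2b+5+8c$.

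Take a curve $C$ of genus $b$ and a reduced divisor $Z$ of degree $c$. Let $V$ be a sum of two line bundles, of total degree $d$, whose degrees differ by at most one. The coefficients of a sextic $\Phi\in H^0(\operatorname{Sym}^6V\otimes(\det V)^{-2})$ lie in line bundles of degree at least $d-3\ge2b+2+8c$. So we can impose
$$\Phi\equiv(x^3+t^7)(1+tx^3)\pmod{t^8}$$
at each point of $Z$, and still prescribe the $2$-jet of $\Phi$ at any point of $\mathbb P(V)$ not over $Z$.

By a dimension count, the general such cover $y^2=\Phi$ is smooth away from $Z$ when $p\ne2$. When $p=2$ it has only $A_1$-points there, since $d\Phi=0$ and $\Phi_{xt}=0$ impose three conditions. By Lemma 2.5 and (9), the relatively minimal model $S$ has invariants $(\chi,K^2)$.

Resolution lowers $\chi$ by one at each point of $Z$. So $f_*\omega_S$ contains $V\otimes\omega_C(-Z)$, which is globally generated. Hence $|K_S|$ has no horizontal fixed component, and $K_S$ is nef. Finally $K^2>0$, because the hypothesis forces $\chi\ge37$. ∎

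### 4.2. Hyperelliptic examples for $p\ge5$

The equation $du=u^3d\phi$ is integrable, with first integral $u^{-2}+2\phi$. Its type at a point depends only on $n=\operatorname{ord}d\phi+1$ modulo $2p$, and $n$ is prime to $p$. We denote this type by $\tau[n]$ and call it *hyperelliptic*.

Here $\bar\mu=n/2$ and $\nu=0$. For even $n$ we get $(a_1,a_2,a_3)\equiv(2/n,-1/n,-1/n)\pmod p$. For odd $n$ we get $a_1\equiv1/n\pmod p$, so all types of the second kind are hyperelliptic.

**Proposition 4.1.** *Let $n_1,\dots,n_r$ be prime to $p$. For every large $b$ with $2b-2\equiv\sum(n_i-1)\pmod{2p}$, there is an equation $du=u^3d\phi$ on a curve of genus $b$ with types $\tau[n_1],\dots,\tau[n_r]$ at $r$ points and trivial type elsewhere.*

*Proof.* On the curve $w^p-w=\phi^{2p-1}$ we have $\operatorname{div}(d\phi)=2p(p-2)\infty$. Apply Lemma 3.1 to this curve, with $q=p$, $v_i\ne\infty$ and $d_i=n_i-1$. ∎

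The congruence has solutions exactly when an even number of the $n_i$ are even. With Theorem 2.4 this gives the following.

**Corollary 4.2.** *Consider the sums $\sum\delta(\tau_i)$ over finite families of types in which an even number are of the first kind. Every element of $\Gamma$ is such a sum. Every such sum of hyperelliptic types belongs to $\Gamma$.*

*Proof of Proposition 3.4 for $p\ge5$.* Corollary 4.2 gives $0\in\Gamma$.

Choose $2k$ points of trivial type, and a function $a$ whose divisor is congruent to their sum modulo $2$. Replacing $\phi$ by $a^p\phi$ changes these types to $\tau[p+1]=(p;2,p-1,p-1)$ and leaves all others unchanged. This type has $\chi=g/2$ and $e=2p$. So the invariants increase by $kT$, where
$$T=(g,4g-4),\qquad\delta(T)=4p(g^2-1).$$
By Proposition 4.1, it now suffices to show that the defects of types of the second kind generate $\mathbb Z/4p(g^2-1)$.

For $j=2,3$, let $\tau_j$ be the type of the second kind with $\{a_1,a_2\}=\{j,p-j\}$. One chain of its star has multiplicities $p-j,p-3j,\dots$. Contract the centre, then the curve of multiplicity $p$, then the members of this chain of multiplicity greater than $2j$. No $(-1)$-curve remains. The surviving multiplicities in the two chains are as follows.

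| type | condition | multiplicities | $e$ |
|---|---|---|---|
| $\tau_2$ | $g$ odd | $2$ and $1$ | $1$ |
| $\tau_2$ | $g$ even | $2$ and $3,2,1$ | $3$ |
| $\tau_3$ | $p\equiv1\pmod3$ | $3,1$ and $4,2$ | $3$ |
| $\tau_3$ | $p\equiv2\pmod3$ | $3,2,1$ and $2$ | $3$ |

The sets $J(\tau_2)$ and $J(\tau_3)$ consist of the odd integers in $(p/2,p)$ and in $(p/3,2p/3)$ respectively. Hence $4p\chi(\tau_2)$ equals $g^2-1$ for odd $g$ and $g(g+2)$ for even $g$, while $4p\chi(\tau_3)=4g(g+1)/3$. Therefore
$$\delta(\tau_2)=\begin{cases}2g^2-g-2,&g\text{ odd},\\4g^2-g-3,&g\text{ even},\end{cases}\qquad 3\delta(\tau_3)=13g^2-5g-9.$$
The number $\delta(\tau_2)$ is odd. It is $1$ or $2$ modulo $g+1$, and $-1$ or $-3/2$ modulo $p$. So it is prime to $2p(g+1)$. Also $3\delta(\tau_3)\equiv-1\pmod{g-1}$. Thus no prime factor of $4p(g^2-1)$ divides both defects. ∎

### 4.3. The case $p=5$

*Proof of Theorem 1.2.* If three nonzero residues modulo $5$ have sum zero, two of them are equal. So every type is hyperelliptic. The nontrivial ones are listed below.

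| $n$ | $\tau[n]$ | $\chi$ | $e$ | $\delta$ |
|---|---|---|---|---|
| 2 | $(5;1,2,2)$ | $2/5$ | 4 | 12 |
| 4 | $(5;3,1,1)$ | $1/5$ | 2 | 6 |
| 6 | $(5;2,4,4)$ | $1$ | 10 | 30 |
| 8 | $(5;4,3,3)$ | $4/5$ | 8 | 24 |
| 3 | $(10;7,8,5)$ | $4/5$ | 8 | 24 |
| 7 | $(10;3,2,5)$ | $2/5$ | 3 | 11 |
| 9 | $(10;9,6,5)$ | $6/5$ | 12 | 36 |

By Corollary 4.2, $\Gamma$ is generated by $11$, $24$, $36$ and the sums of two numbers from $\{6,12,24,30\}$. So $\Gamma=11\mathbb N+12\mathbb N+18\mathbb N$. This semigroup has $31$ gaps, of which the largest is $61$.

If $\delta(S)$ is a gap, then $S$ has no extremal fibration, and $K_S^2\le18\chi(\mathcal O_S)$ by Theorem 2.7. Thus $14\chi(\mathcal O_S)\le61$, that is, $\chi(\mathcal O_S)\le4$. ∎

### 4.4. The case $p=3$

*Proof of Proposition 3.4 for $p=3$.* The curve $w^3-w=\phi^5$ has genus $4$ and $\operatorname{div}(d\phi)=6\infty$. Over it consider
$$y^2=(x^3-\phi)(x^3-\phi-1).$$
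Locally $\phi=c^3+\text{unit}\cdot t^n$, with $n=7$ at $\infty$ and $n=1$ elsewhere. Lemma 2.5 gives $H=e=2$. By (7) and (8) the invariants are $(1,22)$, so $0\in\Gamma$.

Next put $u=t^5-1$, and consider the double cover of $\mathbb P^1\times\mathbb P^1$ given by
$$y^2=(u^3x^3+t^{19})(1+tx^3).$$
Here $b=0$ and $d=20$. Over $t=0$, Lemma 2.5 applies with $k_1+k_2=3$. The remaining singular points of the first branch component lie at $x=\infty$, over the zeros of $u$ and over $t=\infty$; they have type $E_6$. The second component is smooth. The two components meet only where $u^3=t^{20}$, at points where both are smooth.

So all singularities with $t\neq0$ are rational double points, and $c=H=3$. The invariants are $(16,29)$ and the defect is $323$.

Take $T=(2,4)$, so that $\delta(T)=40$. By Theorem 3.2 the defect $323$ occurs over a base of positive genus. An étale cyclic base change of degree $j$ prime to $3$ multiplies the defect by $j$. Hence $\Gamma$ meets every class modulo $40$, and Theorem 3.2 gives a ray $z+\mathbb NR$ in each class.

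Finally, add $2k$ general fibres to the branch curve. This creates only double points, so it preserves $H$ and increases $\chi$ by $2k$. The invariants increase by $kT$. ∎

### 4.5. The case $p=2$

*Proof of Proposition 3.4 for $p=2$.* Let $C$ be any curve of genus $b\ge2$, and let $\phi\in\mathbf k(C)$ be a non-square. The equation $y^2=x^5+\phi$ defines an extremal fibration. Locally it becomes $y^2=x^5+t^n$, where $n=\operatorname{ord}d\phi+1$ is odd and matters only modulo $10$. We use three values.

- For $n=1$ the model is smooth, and $(H_v,e_v)=(0,0)$.
- For $n=3$ it has a point $E_8$, and $(H_v,e_v)=(0,8)$.
- For $n=7$ use the model $y^2=tz(x^5+t^2z^5)$. Its resolution has successive multiplicities $3,4,2$ at $x=0$, and one double point at $z=0$. After one contraction there remain four curves, of self-intersections $-3,-2,-2,-2$. So $(H_v,e_v)=(1,3)$.

Write $\operatorname{div}(d\phi)=2\Theta$. Take disjoint reduced divisors $I,J$ of degrees $i,j$ with $3i+j\equiv b-1\pmod5$. Since $\operatorname{Pic}^0(C)$ is divisible, there is a function $a$ with $\Theta+\operatorname{div}a\equiv3I+J\pmod5$. The function $a^2\phi$ then has $n\equiv7$ on $I$, $n\equiv3$ on $J$, and $n\equiv1$ elsewhere. By (8),
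$$5\chi=b-1+2i+4j,\qquad\delta=11i+24j.\tag{12}$$
Increasing $b$ by $5$ adds $R$ to the invariants. Increasing $j$ by $5$ adds $T=(4,8)$, which has defect $120$. The values $11i$ cover all classes modulo $120$, and $i=j=0$ gives $0\in\Gamma$. ∎

This completes the proof of Proposition 3.4, and hence of Theorem 1.1. In characteristic two the construction also gives an explicit range with no exceptions.

**Corollary 4.3.** *If $p=2$, every pair with $\chi\ge51$ and $2\chi-6\le K^2\le32\chi-230$ belongs to $\mathcal G$.*

*Proof.* If $K^2\le2\chi+23$, apply Proposition 3.3. Otherwise write $\delta=11i+24j$ with $0\le i\le23$ and $j\ge0$, which is possible because $\delta\ge230$. Define $b$ by (12). Then $K^2=2\chi+6(b-1)+i$, so $b\ge2$, and the construction above applies. ∎
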